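\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[T1]{fontenc}
\usepackage[margin=28mm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\n}[1]{\left\|#1\right\|}
\newcommand{\step}[2]{\medskip\noindent{\it Step #1. #2}\par\nobreak}

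\begin{document}
\title[Negative mass for continuous scalar-flat metrics]
{Failure of the positive mass theorem and of the Geroch conjecture for
continuous $W^{1,2}$ metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The scalar curvature of a continuous Riemannian metric is defined as a
distribution as soon as the first derivatives of the metric are square
integrable. We show that, in every dimension $n\geq3$, both the positive mass
theorem and the Geroch conjecture are false in this class. We construct
scalar-flat metrics on $\R^n$ with any prescribed negative mass, and we
approximate any smooth metric on a closed manifold uniformly by metrics whose
distributional scalar curvature is as large as we please. The metrics are
smooth outside a compact set of vanishing $(n-2)$-dimensional measure. We also
locate the threshold on closed manifolds: among slowly varying moduli of
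continuity, the counterexamples exist if and only if the Dini condition fails.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Let $g$ be a Riemannian metric on a manifold of dimension $n\geq3$. In local
coordinates, its scalar curvature $R_g$ satisfies
\begin{equation}\label{eq:R}
  R_g\sqrt{\det g}=\partial_kV^k(g,\partial g)+Q(g,\partial g),
\end{equation}
where
\[
  V^k=\sqrt{\det g}\,\big(g^{ij}\Gamma^k_{ij}-g^{ik}\Gamma^j_{ij}\big),\qquad
  Q=\sqrt{\det g}\,g^{ij}\big(\Gamma^k_{il}\Gamma^l_{jk}-\Gamma^k_{ij}\Gamma^l_{kl}\big).
\]
Here $V$ is linear and $Q$ is quadratic in $\partial g$. For
$g\in C^0\cap W^{1,2}_\loc$ we may therefore put
\begin{equation}\label{eq:dist}
  \langle R_g,\varphi\rangle:=\int\big(-V^k\partial_k\varphi+Q\varphi\big)\,dx
\end{equation}
for test functions $\varphi$ supported in a chart. This expression is
continuous in $g\in C^0\cap W^{1,2}$, so it does not depend on the chart. For
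$\kappa\in\R$, we write $R_g\geq\kappa$ \emph{in distributions} if
$\langle R_g,\varphi\rangle\geq\kappa\int\varphi\,d\vol_g$ for all
$\varphi\geq0$. The exponent $2$ is the smallest one for which $Q$ is
integrable in general, and this is the classical setting for distributional
curvature; see Geroch--Traschen \cite{GT87}, LeFloch--Mardare \cite{LM07} and
Lee--LeFloch \cite{LL15}.

Lee and LeFloch proved the positive mass theorem on spin manifolds for
$g\in C^0\cap W^{1,n}_\loc$ with $R_g\geq0$ in distributions. It is natural to
ask whether the consequences of a lower bound on $R_g$ survive in the whole
class $C^0\cap W^{1,2}_\loc$ in which the bound is defined. In this paper we
answer this question negatively, and we determine how much continuity must be
added to $W^{1,2}$ in order to restore them on closed manifolds.

\subsection{Known results}
For smooth metrics, the positive mass theorem of Schoen--Yau \cite{SY79a} and
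Witten \cite{Wit81} says that an asymptotically flat manifold with $R_g\geq0$
has non-negative ADM mass. Its compact counterpart is the Geroch conjecture,
proved by Schoen--Yau \cite{SY79b} for $n\leq7$ and by Gromov--Lawson
\cite{GL80} for all $n$: no smooth metric on $\T^n$ has positive scalar
curvature. Gromov \cite{Gro14} discovered that lower bounds are stable under
uniform convergence. Namely, if smooth metrics with scalar curvature at least
$\kappa$ converge uniformly to a smooth metric $g_0$, then
$R_{g_0}\geq\kappa$. Bamler \cite{Bam16} gave a proof by Ricci flow, and
Burkhardt-Guim \cite{BG19} built on it a notion of lower bound for continuous
metrics. Upper bounds, in contrast, are flexible; see Lohkamp \cite{Loh95}.

Next, we recall the results on singular metrics. Miao \cite{Mia02} and
McFeron--Sz\'ekelyhidi \cite{MS12} treated corners along a hypersurface. For
smaller singular sets we refer to Shi--Tam \cite{ST18} and Li--Mantoulidis
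\cite{LiM19}. Lee--Tam \cite{LT25} proved the positive mass theorem for
continuous metrics that are smooth, with $R_g\geq0$, outside a compact set of
Minkowski codimension larger than two. For merely bounded metrics,
Cecchini--Frenck--Zeidler \cite{CFZ24} found non-removable point singularities
in high dimensions. As for distributional bounds, the strongest result known to
us is the following. It is due to Jiang--Sheng--Zhang \cite{JSZ23} for $p>n$
and to Litzinger--Simon \cite{LS25} for $p>2$.

\begin{prop}[\cite{JSZ23,LS25}]\label{prop:known}
Let $g\in C^0\cap W^{1,p}$ be a metric on a closed manifold, with $p>2$. If
$R_g\geq\kappa$ in distributions, then $g$ is a uniform limit of smooth metrics
with scalar curvature at least $\kappa$.
\end{prop}

We do not use Proposition \ref{prop:known} in our proofs. To our knowledge, the
endpoint $p=2$ has remained open. For the Ricci curvature the endpoint causes
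no loss: Mondino--Ryborz \cite{MR25} showed that on closed manifolds,
distributional and synthetic lower Ricci bounds are equivalent in
$C^0\cap W^{1,2}$.

\subsection{Main results}
By a \emph{modulus} we mean a continuous, increasing, concave function $\omega$
on $[0,\infty)$ with $\omega(0)=0$. We call it \emph{slowly varying} if
$\omega(r/2)/\omega(r)\to1$ as $r\to0$. We write $g\in C^\omega$ if, locally in
charts, $|g_{ij}(x)-g_{ij}(y)|\leq C\omega(|x-y|)$. We distinguish two cases:
\[
  \text{(D)}\quad\int_0^1\frac{\omega(r)}{r}\,dr<\infty,
  \qquad\qquad
  \text{(N)}\quad\int_0^1\frac{\omega(r)}{r}\,dr=\infty .
\]
For instance, a modulus equal to $|\log r|^{-\beta}$ near $0$ is slowly
varying, and it satisfies (N) exactly when $\beta\leq1$.

\begin{thm}\label{thm:main}
Let $n\geq3$ and $\varepsilon>0$, and let $\omega$ be a slowly varying modulus
satisfying {\rm (N)}.
\begin{enumerate}[label={\rm(\roman*)}]
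\item For every $\mathfrak m<0$ there is a metric
$g\in C^\omega\cap W^{1,2}_\loc$ on $\R^n$ such that
\[
  |g-\delta|\leq\varepsilon,\qquad R_g=0\ \text{ in distributions on }\R^n,
\]
where $\delta$ is the Euclidean metric, and such that outside a ball
\[
  g=u^{\frac4{n-2}}\delta,\qquad \Delta u=0,\qquad
  u=1+\frac{\mathfrak m}{2}|x|^{2-n}+O(|x|^{1-n}).
\]
In particular, $g$ is complete and asymptotically flat with ADM mass
$\mathfrak m$.
\item For every closed smooth Riemannian manifold $(M^n,g_0)$ and every
$\kappa\in\R$, there is a metric $g\in C^\omega\cap W^{1,2}$ on $M$ such that
\[
  |g-g_0|_{g_0}\leq\varepsilon,\qquad R_g\geq\kappa\ \text{ in distributions on }M.
\]
\end{enumerate}
In both cases $g$ is smooth outside a compact set $\Sigma$ of Lebesgue measure
zero. If moreover $\int_0^1\omega(r)^2r^{-1}dr=\infty$, then
$\mathcal H^{n-2}(\Sigma)=0$.
\end{thm}

The choice $\omega(r)=|\log r|^{-1/2}$ satisfies all of these assumptions. Our
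second result shows that (N) cannot be dropped from (ii).

\begin{thm}\label{thm:Dini}
Let $\omega$ be a modulus satisfying {\rm (D)}, and let
$g\in C^\omega\cap W^{1,2}$ be a metric on a closed manifold. If
$R_g\geq\kappa$ in distributions, then $g$ is a uniform limit of smooth metrics
with scalar curvature at least $\kappa$.
\end{thm}

\begin{cor}\label{cor:iff}
Let $n\geq3$, let $M^n$ be a closed manifold, and let $\omega$ be a slowly
varying modulus. Then the following are equivalent.
\begin{enumerate}[label={\rm(\alph*)}]
\item $\omega$ satisfies {\rm (D)}.
\item For every $\kappa$, each metric $g\in C^\omega\cap W^{1,2}$ on $M$ with
$R_g\geq\kappa$ in distributions is a uniform limit of smooth metrics with
scalar curvature at least $\kappa$.
\item No metric $g\in C^\omega\cap W^{1,2}$ on $\T^n$ satisfies $R_g\geq1$ in
distributions.
\end{enumerate}
\end{cor}

\begin{rem}
We comment on these statements.
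\begin{enumerate}[label=\arabic*.]
\item Proposition \ref{prop:known} is false for $p=2$, on every closed manifold
of dimension at least three. The distributional notion of lower bound therefore
differs from the notion defined by uniform approximation. It is not closed
under uniform convergence, and it imposes no topological restriction.
\item In dimension three, the metrics in Theorem \ref{thm:main} (i) are
time-symmetric weak solutions of the vacuum constraint equations on all of
$\R^3$. They lie in the Geroch--Traschen class and have negative mass.
\item A compact set with $\mathcal H^{n-2}(\Sigma)=0$ need not be removable for
the positive mass theorem, even if the metric is continuous, belongs to
$W^{1,2}_\loc$ and is scalar-flat off $\Sigma$. This should be compared with
\cite{LT25}.
\item Theorem \ref{thm:Dini} concerns closed manifolds. We do not prove an
asymptotically flat version of it here.
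\end{enumerate}
\end{rem}

\subsection{Outline of the proof}
Our starting point is Fujii's construction \cite{Fuj26} of non-trivial steady
Navier--Stokes flows in critical Besov spaces. That equation, like
\eqref{eq:R}, is the sum of a linear term and a quadratic term. Fujii cancels
the linear term of each stage by the low-frequency part of the quadratic
self-interaction of a finer stage. He spreads the finer stage over a long range
of scales, with amplitudes proportional to $\ell^{-1/2}$ at the $\ell$th scale.
Each scale is then very small, but the quadratic effects add up along a
divergent series, and the convergence of that series marks the exact borderline
of uniqueness. We transfer this idea to scalar curvature.

For $g=u^{4/(n-2)}\delta$ and $c_n=4(n-1)/(n-2)$, the identity \eqref{eq:R}
reads
\[
  R_g\sqrt{\det g}=-c_n\operatorname{div}(u\nabla u)+c_n|\nabla u|^2 .
\]
Thus fine structure in $u$ produces a positive quadratic term. Suppose that all
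the negative curvature, of total amount about $D_k$, sits in small balls.
Replace each of them by a fixed number of smaller balls, in such a way that $u$
changes by a relative amount $a_k$. The quadratic term absorbs a fraction
comparable to $a_k$ of the defect, so that
\begin{equation}\label{eq:heur}
  D_{k+1}\leq(1-ca_k)D_k .
\end{equation}
If $a_k\to0$ and $\sum a_k=\infty$, the defect disappears although the
amplitudes tend to zero. We carry out all the stages at once: $u$ will be the
harmonic function that vanishes on a Cantor set whose relative capacity at the
$k$th scale is comparable to $a_k$.

The difficulty is that the relative changes of $u$ accumulate as well. The
limit $u^{4/(n-2)}\delta$ degenerates on the Cantor set, so it is not a
Riemannian metric. The main observation is that this degeneration can be
removed by a change of coordinates. At the $k$th scale the metric is a constant
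multiple of $\delta$ up to a relative error $O(a_k)$, and we absorb the
constant by shrinking the coordinate ball. In the new coordinates the metric is
$\delta+O(a_k)$ at the $k$th scale, so it is continuous. The Dirichlet energy
at that scale is $O(a_kD_k)$, which is summable by \eqref{eq:heur}.

Several ingredients are classical. Conformal factors vanishing on a surface are
the model for the zero area singularities of Bray--Jauregui \cite{BJ13}, whose
relation to negative mass and capacity is known. For capacities of Cantor sets
see Carleson \cite{Car67}, and for piecewise radial maps between Cantor sets
see Gehring--V\"ais\"al\"a \cite{GV73}. On a closed manifold we use a cloud of
small obstacles, as in Cioranescu--Murat \cite{CM82}. The proof of Theorem
\ref{thm:Dini} follows the smoothing and Ricci flow method of
\cite{Mia02,MS12,ST18}, with a curvature bound adapted to $\omega$.

\subsection{Organization of the paper}
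Section \ref{sec:pre} fixes the notation and states the standard tools. Section
\ref{sec:pot} is devoted to potentials on thin Cantor sets, and it contains the
rigorous form of \eqref{eq:heur}. The change of coordinates is constructed in
Section \ref{sec:coord}. We prove Theorem \ref{thm:main} in Section
\ref{sec:main}, and Theorem \ref{thm:Dini} and Corollary \ref{cor:iff} in
Section \ref{sec:Dini}.

\section{Preliminaries}\label{sec:pre}

The letters $C$ and $c$ stand for positive constants whose values may change,
and $X\sim Y$ means $cX\leq Y\leq CX$. Balls are closed. We write
$B=B(0,1)\subset\R^n$, and $tB'$ for the dilation of a ball $B'$ about its
center. For a kernel $G$ and a positive measure $\mu$, we put
$G\mu(x)=\int G(x,y)\,d\mu(y)$, and $\n\mu$ is the total mass of $\mu$. We fix
$\chi\in C^\infty(\R^n;[0,1])$ that equals $1$ on $\frac32B$ and is supported
in the interior of $2B$.

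We first record a criterion for the absence of curvature on a singular set.

\begin{lemm}\label{lemm:remov}
Let $g\in C^0\cap W^{1,2}$ be a metric on $B$ that is smooth outside a compact
subset $\Sigma$ of the interior. Suppose that there are smooth functions
$0\leq\zeta_k\leq1$, equal to $1$ near $\Sigma$, such that
\begin{equation}\label{eq:cut}
  |\supp\zeta_k|\to0,\qquad\int_B|\nabla g||\nabla\zeta_k|\,dx\to0 .
\end{equation}
If $R_g\geq\kappa$ (resp.\ $R_g=0$) outside $\Sigma$, then the same holds in
distributions in the interior of $B$.
\end{lemm}

\begin{proof}
For a test function $\varphi$, \eqref{eq:dist} and \eqref{eq:cut} give
\[
  |\langle R_g,\varphi\zeta_k\rangle|
  \leq C\int_B|\nabla g||\nabla\zeta_k|
  +C\int_{\supp\zeta_k}\big(|\nabla g|+|\nabla g|^2\big)\to0 .
\]
Hence $\langle R_g,\varphi\rangle=\lim_k\int R_g\,\varphi(1-\zeta_k)\,d\vol_g$,
and the claim follows.
\end{proof}

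Next, let $(M,g_0)$ be closed and connected, with distance $d$. The Green
function $G$ of $L=-\Delta_{g_0}+1$ is symmetric, and it satisfies $G1=1$ and
\begin{equation}\label{eq:Green}
  G(x,y)\sim d(x,y)^{2-n},\qquad|\nabla G(x,y)|\leq Cd(x,y)^{1-n}.
\end{equation}
A compact set $E$ satisfies the \emph{Wiener condition} if, in coordinates,
\[
  \int_0^1\capa\big(E\cap B(x,r)\big)\,r^{1-n}\,dr=\infty
  \qquad\text{for every }x\in E,
\]
where $\capa$ is the Newtonian capacity. Every point of such a set is regular
for the Dirichlet problem in its complement; see \cite{LSW63} and
\cite[Section 8.10]{GTr01}. We use this in the following form.

\begin{lemm}\label{lemm:bal}
Let $E\neq\varnothing$ be a compact null set satisfying the Wiener condition.
\begin{enumerate}[label={\rm(\roman*)}]
\item If $E\subset\R^n$ and $G(x,y)=|x-y|^{2-n}$, there is a finite positive
measure $\mu$ on $E$ such that $G\mu$ is continuous and equals $1$ on $E$.
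\item If $E\subset M$, $G$ is the Green function of $L$, and $f\geq0$ is
smooth, there is a finite positive measure $\mu$ on $E$ such that
$u=1+Gf-G\mu$ is continuous, vanishes on $E$, and is positive on
$M\setminus E$.
\end{enumerate}
\end{lemm}

Indeed, in (i) $\mu$ is the equilibrium measure. In (ii) one solves $Lu=1+f$ in
$M\setminus E$ with $u=0$ on $E$. Then $u$ is a non-negative subsolution across
$E$, and $\mu=1+f-Lu$ is the measure given by the Riesz representation.

Finally, we recall the Ricci--DeTurck flow with a smooth background metric
$\bar g$ on a closed manifold. If $\nabla$ is the connection of $\bar g$, it
has the form
\begin{equation}\label{eq:RDT}
  \partial_tg-g^{ab}\nabla_a\nabla_bg=\mathcal N_0(g)+\mathcal N_2(g)(\nabla g,\nabla g).
\end{equation}
Here $\mathcal N_0$ and $\mathcal N_2$ are smooth, and for $g$ close to
$\bar g$ the coefficient $\mathcal N_2$ is bounded by a dimensional constant. A
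smooth solution is the pull-back of a Ricci flow by a family of
diffeomorphisms.

\begin{lemm}[\cite{Sim02}]\label{lemm:Simon}
There is $\eta_n>0$ with the following property. For $0<\eta\leq\eta_n$ there
are $T>0$ and $C_j$, depending only on $\bar g$ and $\eta$, such that every
smooth metric with $(1+\eta)^{-1}\bar g\leq g(0)\leq(1+\eta)\bar g$ generates a
smooth solution of \eqref{eq:RDT} on $[0,T]$ with
\[
  (1+2\eta)^{-1}\bar g\leq g(t)\leq(1+2\eta)\bar g,\qquad
  |\nabla^jg(t)|\leq C_jt^{-j/2}\quad(j\geq1).
\]
\end{lemm}

\section{Potentials on thin Cantor sets}\label{sec:pot}

In this section and the next one, $\{a_k\}_{k\geq0}$ is a sequence such that
\begin{equation}\label{eq:a}
  0<a_{k+1}\leq a_k\leq2a_{k+1},\qquad a_0\leq\tfrac12,\qquad
  a_k\to0,\qquad\sum_ka_k=\infty .
\end{equation}
The constants do not depend on this sequence.

\subsection{The Cantor set}
Let $m=160^n$ and $N=m^{n-2}$. A maximal $(40/m)$-separated subset of
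$\frac14B$ has at least $(m/160)^n\geq N$ points. We fix $N$ of them and call
them $z_1,\dots,z_N$. Put $T_k=\prod_{j<k}(1-a_j)$. Since
$T_k-T_{k+1}=a_kT_k$ and $T_k\to0$, we have $\sum_{j\geq k}a_jT_j=T_k$. We
define radii $r_k$ by
\begin{equation}\label{eq:r}
  N^kr_k^{n-2}a_kT_k=a_0 .
\end{equation}
Then $r_0=1$, and \eqref{eq:a} yields
\begin{equation}\label{eq:ratio}
  \frac1m\leq\frac{r_{k+1}}{r_k}\leq\frac4m .
\end{equation}

Let $\I_k=\{1,\dots,N\}^k$, with $\I_0=\{\varnothing\}$, and let $Ii$ denote
the word $I$ followed by the letter $i$. For $I\in\I_k$ we set
\[
  x_\varnothing=0,\qquad x_{Ii}=x_I+r_kz_i,\qquad B_I=B(x_I,r_k),\qquad
  A_I=B_I\setminus\bigcup_i\operatorname{int}B_{Ii},
\]
and we define
\[
  E=\bigcap_k\bigcup_{I\in\I_k}B_I,\qquad E_I=E\cap B_I .
\]
By \eqref{eq:ratio}, the centers $x_{Ii}$ are at mutual distances at least
$10r_{k+1}$, and the balls $2B_{Ii}$ are disjoint and lie in $\frac13B_I$. In
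particular $E_I\subset\frac13B_I$. The set $E$ is a null set, the sets $A_I$
cover $B\setminus E$, and
\begin{equation}\label{eq:sep}
  |x-y|\sim r_k\quad\text{if}\quad
  (x,y)\in A_I\times E_I\quad\text{or}\quad
  (x,y)\in B_{Ii}\times(E_I\setminus E_{Ii}).
\end{equation}
Let $\nu_I$ be the probability measure on $E_I$ that gives equal masses to the
descendants of $E_I$ in each generation.

\begin{lemm}\label{lemm:nu}
For $I\in\I_k$ and $x\in E_I$, we have
\begin{equation}\label{eq:nu}
  \int|x-y|^{2-n}\,d\nu_I(y)\sim\frac{r_k^{2-n}}{a_k}
\end{equation}
with constants depending only on $n$. Moreover, $E$ satisfies the Wiener
condition.
\end{lemm}

\begin{proof}
For $j\geq k$, let $I_j\in\I_j$ be the word with $x\in E_{I_j}$. The set
$E_{I_j}\setminus E_{I_{j+1}}$ has $\nu_I$-measure $N^{k-j}(1-1/N)$, and
$\nu_I$ has no atoms. By \eqref{eq:sep} and \eqref{eq:r}, the integral is
comparable to
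\[
  \sum_{j\geq k}N^{k-j}r_j^{2-n}=\frac{N^k}{a_0}\sum_{j\geq k}a_jT_j
  =\frac{N^kT_k}{a_0}=\frac{r_k^{2-n}}{a_k}.
\]
The capacity of a set is at least the reciprocal of the energy of any
probability measure on it. Hence
$\capa(E\cap B(x,2r_k))\geq\capa(E_I)\geq ca_kr_k^{n-2}$. The intervals
$[2r_k,4r_k]$ are disjoint, so the Wiener integral diverges together with
$\sum_ka_k$.
\end{proof}

\subsection{Functions vanishing on the Cantor set}
Given $K\geq1$, we consider the following hypotheses on $B$.
\begin{enumerate}[label={\rm(H\arabic*)}]
\item\label{H1} $G$ is a symmetric kernel, of class $C^1$ off the diagonal,
with
\[
  K^{-1}|x-y|^{2-n}\leq G(x,y)\leq K|x-y|^{2-n},\qquad
  |\nabla_xG(x,y)|\leq K|x-y|^{1-n}.
\]
\item\label{H2} $h\in C^1(B)$ satisfies $|h-1|+|\nabla h|\leq Ka_0$, and $\mu$
is a finite positive measure on $E$. The function $u=h-G\mu$ vanishes on $E$
and is smooth on $B\setminus E$.
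\end{enumerate}

\begin{prop}\label{prop:u}
Assume \ref{H1} and \ref{H2}, and let $a_0$ be small in terms of $n$ and $K$.
Then there are numbers $u_I>0$, with $u_\varnothing=h(0)$, such that for
$I\in\I_k$
\begin{gather}
  |u_{Ii}-u_I|\leq Ca_ku_I,\label{eq:u1}\\
  |u-u_I|+r_k|\nabla u|\leq Ca_ku_I\quad\text{on }A_I.\label{eq:u2}
\end{gather}
Moreover, $\n\mu\sim a_0$, and the quantities
$P_k=a_kr_k^{n-2}\sum_{I\in\I_k}u_I^2$ satisfy
\begin{equation}\label{eq:P}
  \lim_{k\to\infty}P_k=0,\qquad\sum_ka_kP_k\leq Ca_0 .
\end{equation}
The constants depend only on $n$ and $K$.
\end{prop}

\begin{proof}
Let $\mu_I$ be the restriction of $\mu$ to $E_I$, and put
\[
  h_I=h-G(\mu-\mu_I),\qquad u_I=h_I(x_I).
\]
Then $h_I\in C^1(B_I)$ and $u=h_I-G\mu_I$ on $B_I$. In particular,
$G\mu_I=h_I$ on $E_I$.

\step{1}{Pointwise estimates.}
We prove by induction on $k$ that, for a suitable $K_1=K_1(n,K)$,
\begin{equation}\label{eq:ind}
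  u_I>0,\qquad r_k\sup_{B_I}|\nabla h_I|\leq K_1a_ku_I\qquad(I\in\I_k).
\end{equation}
We take $K_1\geq2K$ and then require $K_1a_0\leq1/4$. The case $k=0$ follows
from \ref{H2}.

Suppose that \eqref{eq:ind} holds for $I\in\I_k$. Then $u_I/2\leq h_I\leq2u_I$
on $B_I$. By the symmetry of $G$,
\[
  \int h_I\,d\nu_I=\int G\mu_I\,d\nu_I=\int G\nu_I\,d\mu_I ,
\]
and \eqref{eq:nu} gives
\begin{equation}\label{eq:mass}
  \n{\mu_I}\sim a_kr_k^{n-2}u_I
\end{equation}
with constants independent of $K_1$. Since $h_{Ii}-h_I=-G(\mu_I-\mu_{Ii})$, it
follows from \eqref{eq:sep}, \eqref{eq:mass} and \ref{H1} that
\[
  |h_{Ii}-h_I|+r_k|\nabla(h_{Ii}-h_I)|\leq K_2a_ku_I\quad\text{on }B_{Ii},
\]
where $K_2=K_2(n,K)$. We now fix $K_1=\max\{2K,K_2\}$. Then
$|u_{Ii}-u_I|\leq2K_1a_ku_I\leq u_I/2$, which proves \eqref{eq:u1} and
$u_{Ii}>0$. Furthermore, by \eqref{eq:ratio},
\[
  r_{k+1}\sup_{B_{Ii}}|\nabla h_{Ii}|\leq\frac4m\cdot2K_1a_ku_I
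  \leq\frac{32}{m}K_1a_{k+1}u_{Ii}\leq K_1a_{k+1}u_{Ii}.
\]
This closes the induction. On $A_I$, \eqref{eq:sep} and \eqref{eq:mass} give
$|G\mu_I|+r_k|\nabla G\mu_I|\leq Ca_ku_I$, and \eqref{eq:u2} follows. The case
$k=0$ of \eqref{eq:mass} is $\n\mu\sim a_0$.

\step{2}{Decay of the defect.}
Consider the total self-interaction of the $k$th generation,
\[
  D_k=\sum_{I\in\I_k}\int G\mu_I\,d\mu_I=\sum_{I\in\I_k}\int h_I\,d\mu_I .
\]
By \eqref{eq:mass}, we have $D_k\sim P_k$. The difference $D_k-D_{k+1}$ is the
interaction between siblings. Since $\n{\mu_{Ii}}\sim\n{\mu_I}$ by
\eqref{eq:mass} and \eqref{eq:u1}, we obtain
\[
  D_k-D_{k+1}=\sum_{I\in\I_k}\sum_{i\neq i'}\int G\mu_{Ii}\,d\mu_{Ii'}
  \geq c\sum_{I\in\I_k}r_k^{2-n}\n{\mu_I}^2\geq ca_kD_k .
\]
Thus $D_k\leq D_0\exp(-c\sum_{j<k}a_j)\to0$. Summing the same inequality gives
$\sum_ka_kD_k\leq CD_0\leq Ca_0$. This proves \eqref{eq:P}.
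\end{proof}

\section{Change of coordinates and the singular metric}\label{sec:coord}

We now turn the degenerate conformal metric into a continuous one. We add a
third hypothesis.
\begin{enumerate}[label={\rm(H\arabic*)},start=3]
\item\label{H3} $\gamma$ is a smooth metric on $B$ with
$|\gamma-\delta|+|\nabla\gamma|\leq a_0$.
\end{enumerate}

\begin{thm}\label{thm:local}
Assume \ref{H1}--\ref{H3}, and let $a_0$ be small in terms of $n$ and $K$. Then
$u>0$ on $B\setminus E$, and there is a homeomorphism $F$ of $B$ with the
following properties. It is the identity outside $\frac13B$, and it maps
$B\setminus E$ diffeomorphically onto $B\setminus\Sigma$, where $\Sigma=F(E)$.
The metric
\[
  g=F_*\big(u^{\frac4{n-2}}\gamma\big)
\]
extends continuously to $B$, and, with $C=C(n,K)$:
\begin{enumerate}[label={\rm(\roman*)}]
\item $|g-\delta|\leq Ca_0$, and $|g(y)-g(y')|\leq Ca_k$ whenever
$|y-y'|\leq(2m)^{-k}$;
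\item $g\in W^{1,2}(B)$;
\item $|\Sigma|=0$, and there are cutoff functions as in Lemma
\ref{lemm:remov};
\item $\mathcal H^{n-2}(\Sigma)=0$ if $\sum_ka_k^2=\infty$.
\end{enumerate}
\end{thm}

\begin{proof}
The positivity of $u$ follows from \eqref{eq:u2}. We divide the rest of the
proof into three steps. Throughout, $I\in\I_k$.

\step{1}{Construction of $F$.}
Put $\lambda_\varnothing=1$ and $\lambda_I=u_I^{2/(n-2)}$ for $k\geq1$. By
Proposition \ref{prop:u} and $|u_\varnothing-1|\leq Ka_0$,
\begin{equation}\label{eq:lambda}
  \Big|\frac{\lambda_{Ii}}{\lambda_I}-1\Big|\leq Ca_k\leq\frac12,\qquad
  \Big|\frac{u^{\frac2{n-2}}}{\lambda_I}-1\Big|
  +r_k\Big|\nabla\frac{u^{\frac2{n-2}}}{\lambda_I}\Big|\leq Ca_k
  \quad\text{on }A_I .
\end{equation}
Define points $y_I$ and similarities $S_I$ inductively by
\[
  y_\varnothing=0,\qquad S_I(x)=y_I+\lambda_I(x-x_I),\qquad y_{Ii}=S_I(x_{Ii}),
\]
and set
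\[
  F_I(x)=S_I(x)+\sum_{i=1}^N(\lambda_{Ii}-\lambda_I)\,
  \chi\Big(\frac{x-x_{Ii}}{r_{k+1}}\Big)(x-x_{Ii}).
\]
From \eqref{eq:lambda} and \eqref{eq:ratio} we get
\begin{equation}\label{eq:DF}
  |\lambda_I^{-1}DF_I-\Id|+r_k|\lambda_I^{-1}D^2F_I|\leq Ca_k\leq\tfrac12
  \quad\text{on }\R^n .
\end{equation}
Hence $F_I$ is a diffeomorphism of $\R^n$. It equals $S_I$ outside $\frac13B_I$
and $S_{Ii}$ on $\frac32B_{Ii}$.

Let $B_I'=S_I(B_I)$. This is the ball with center $y_I$ and radius
$s_I=\lambda_Ir_k$. The map $F_I$ sends $B_I$ onto $B_I'$, and it sends the
balls $B_{Ii}$ onto the balls $B_{Ii}'$. The latter are therefore disjoint and
lie in $\frac13B_I'$. Consequently, $F_I$ maps $A_I$ onto
$A_I'=B_I'\setminus\bigcup_i\operatorname{int}B'_{Ii}$. We also note that
\begin{equation}\label{eq:s}
  (2m)^{-k}\leq s_I\leq(8/m)^k,\qquad
  \sum_{I\in\I_k}s_I^{n-2}\leq\frac{CP_k}{a_k}.
\end{equation}

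Define $F=F_I$ on $A_I$. Near $\partial B_{Ii}$ both $F_I$ and $F_{Ii}$ equal
$S_{Ii}$. So $F$ is a diffeomorphism from $B\setminus E$ onto
$B\setminus\Sigma$, where $\Sigma=\bigcap_k\bigcup_{I\in\I_k}B'_I$. We extend
$F$ to $E$ by requiring $F(B_I)=B_I'$ for all $I$. Since the radii tend to
zero, the extension is a continuous bijection of $B$, hence a homeomorphism.

\step{2}{Estimates of $g$.}
For $x\in A_I$, put $J(x)=\lambda_I^{-1}DF_I(x)$. In matrix form,
\[
  g(F(x))=\Big(\frac{u(x)^{\frac2{n-2}}}{\lambda_I}\Big)^2
  J(x)^{-\top}\gamma(x)J(x)^{-1}.
\]
We have $r_k|\nabla\gamma|\leq2^{-k}a_0\leq a_k$. Together with
\eqref{eq:lambda} and \eqref{eq:DF}, this gives the main estimate
\begin{equation}\label{eq:g}
  |g-\gamma(x_I)|+s_I|\nabla g|\leq Ca_k\quad\text{on }A_I' .
\end{equation}
If $I'$ is a descendant of $I$, then $|\gamma(x_{I'})-\gamma(x_I)|\leq a_k$.
Hence $|g-\gamma(x_I)|\leq Ca_k$ on all of $B_I'\setminus\Sigma$. As $a_k\to0$,
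the metric extends continuously to $\Sigma$, and $|g-\delta|\leq Ca_0$.

Let $\chi_I(y)=\chi(2(y-y_I)/s_I)$. This function is supported in $B_I'$ and
equals $1$ on $\frac34B_I'$, so its gradient is supported in $A_I'$. Put
\[
  \zeta_k=\sum_{I\in\I_k}\chi_I,\qquad
  g_k=(1-\zeta_k)g+\sum_{I\in\I_k}\chi_I\gamma(x_I).
\]
Then $g_k$ is smooth and $|g_k-g|\leq Ca_k$. By \eqref{eq:g}, we have
$|\nabla g_k|\leq Ca_j/s_{I'}$ on $A'_{I'}$ for $I'\in\I_j$ and $j\leq k$, and
$\nabla g_k=0$ elsewhere. Since $a_j\leq2^{k-j}a_k$, \eqref{eq:s} shows that
$|\nabla g_k|\leq Ca_k(2m)^k$ on $B$. This proves (i). Moreover, by
\eqref{eq:s} and \eqref{eq:P},
\[
  \int_B|\nabla g_k|^2\,dy\leq C\sum_{j\leq k}a_j^2\sum_{I'\in\I_j}s_{I'}^{n-2}
  \leq C\sum_ja_jP_j\leq Ca_0 .
\]
Letting $k\to\infty$, we obtain (ii).

\step{3}{The singular set.}
The function $\zeta_k$ equals $1$ near $\Sigma$. By \eqref{eq:s}, \eqref{eq:g}
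and \eqref{eq:P},
\begin{gather*}
  |\supp\zeta_k|\leq C(8/m)^{2k}\frac{P_k}{a_k}\to0,\\
  \int_B|\nabla g||\nabla\zeta_k|\,dy\leq Ca_k\sum_{I\in\I_k}s_I^{n-2}\leq CP_k\to0 .
\end{gather*}
This proves (iii). Finally, $\sum_ka_k^2\,(P_k/a_k)<\infty$ by \eqref{eq:P}. If
$\sum_ka_k^2=\infty$, then $\liminf_kP_k/a_k=0$, and (iv) follows from
\eqref{eq:s}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Since $\omega$ is slowly varying, there is $k_0\geq0$ such that
$\omega((2m)^{-k})\leq2\omega((2m)^{-k-1})$ for all $k\geq k_0$. For a small
parameter $a_0$, we put
\[
  a_k=a_0\,\frac{\omega((2m)^{-k-k_0})}{\omega((2m)^{-k_0})} .
\]
By (N), this sequence satisfies \eqref{eq:a}. With this choice, Theorem
\ref{thm:local} (i) gives $g\in C^\omega$. Also, $\sum_ka_k^2=\infty$ if
$\int_0^1\omega(r)^2r^{-1}dr=\infty$. The assertions about $\Sigma$ and the
regularity of $g$ will therefore follow from Theorem \ref{thm:local}.

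Recall that for a smooth metric $\gamma$ and a smooth function $u>0$,
\begin{equation}\label{eq:conf}
  R_{u^{4/(n-2)}\gamma}=u^{-\frac{n+2}{n-2}}\big(-c_n\Delta_\gamma u+R_\gamma u\big),
  \qquad c_n=\frac{4(n-1)}{n-2}.
\end{equation}

\subsection{Negative mass}
Let $G(x,y)=|x-y|^{2-n}$, $h=1$ and $\gamma=\delta$, and let $\mu$ be given by
Lemmas \ref{lemm:nu} and \ref{lemm:bal} (i). Then \ref{H1}--\ref{H3} hold with
$K=n$, and $u=1-G\mu$ is harmonic on $\R^n\setminus E$. We have
$\n\mu\sim a_0$ by Proposition \ref{prop:u}. Hence $|u-1|\leq Ca_0$ outside
$B$, and
\[
  u=1-\n\mu\,|x|^{2-n}+O(|x|^{1-n})\qquad(|x|\to\infty).
\]
Extend the map $F$ of Theorem \ref{thm:local} by the identity, and let
$g=F_*(u^{4/(n-2)}\delta)$. By \eqref{eq:conf}, $R_g=0$ outside $\Sigma$, and
Lemma \ref{lemm:remov} gives $R_g=0$ in distributions on $\R^n$. We have
$|g-\delta|\leq Ca_0\leq\varepsilon$ for small $a_0$, and the mass of $g$ is
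$-2\n\mu<0$. Replacing $g_{ij}(y)$ by $g_{ij}(y/t)$ with $t>0$ multiplies the
mass by $t^{n-2}$ and preserves the other properties. This proves (i).

\subsection{Closed manifolds}
We may assume that $M$ is connected. Let $G$ be the Green function of
$L=-\Delta_{g_0}+1$. We use three parameters: $a_0$ is small, $A\geq1$ is
large, and $\rho$ is small in terms of both. The constants below depend only on
$(M,g_0)$.

\step{1}{A cloud of Cantor sets.}
Let $\{p_i\}$ be a maximal $\rho$-separated subset of $M$. Choose a smooth
partition of unity $\{\theta_i\}$ with $\supp\theta_i\subset B(p_i,2\rho)$ and
$\int\theta_i\,d\vol_{g_0}\sim\rho^n$. Define $\sigma$ by
\[
  a_0\sigma^{n-2}=A\rho^n .
\]
Then $\sigma/\rho\to0$ as $\rho\to0$, and we assume $\sigma<\rho/10$. In normal
coordinates at $p_i$, let $E^i=\sigma E$, and let $\nu^i$ be the corresponding
copy of $\nu_\varnothing$. By \eqref{eq:Green} and \eqref{eq:nu},
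\begin{equation}\label{eq:nui}
  G\nu^i\sim\frac{\sigma^{2-n}}{a_0}\quad\text{on }E^i .
\end{equation}
Lemma \ref{lemm:bal} (ii) with $f=0$ provides a positive measure $e_i$ on $E^i$
such that $Ge_i$ is continuous and equals $1$ on $E^i$. Integrating this
identity against $\nu^i$ and using \eqref{eq:nui}, we find
$\n{e_i}\sim a_0\sigma^{n-2}=A\rho^n$. Put
\[
  f_i=\frac{\n{e_i}\,\theta_i}{\int\theta_i\,d\vol_{g_0}},\qquad f=\sum_if_i .
\]
The function $f$ is smooth and $f\sim A$. We apply Lemma \ref{lemm:bal} (ii) to
$E^*=\bigcup_iE^i$ and $f$, and obtain $u=1+Gf-G\mu$. Thus $u=0$ on $E^*$, and
\begin{equation}\label{eq:ueq}
  u>0,\qquad-\Delta_{g_0}u=f+1-u\qquad\text{on }M\setminus E^* .
\end{equation}

\step{2}{The conformal factor away from the Cantor sets.}
Let $x\in M$, and let $p_i$ be a point of the net nearest to $x$. We claim that
\begin{equation}\label{eq:far}
  \Big|Gf(x)-\sum_{j\neq i}Ge_j(x)\Big|\leq CA\rho .
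\end{equation}
The number of indices $j$ with $d(x,p_j)\leq10\rho$ is bounded. For these,
$Gf_j(x)\leq CA\rho^2$. If in addition $j\neq i$, then $d(x,E^j)\geq\rho/4$, so
$Ge_j(x)\leq CA\rho^2$. For the remaining indices, we use that $f_j$ and $e_j$
have the same mass and are supported in $B(p_j,2\rho)$. By \eqref{eq:Green},
\[
  |Gf_j(x)-Ge_j(x)|\leq CA\rho^{n+1}d(x,p_j)^{1-n}.
\]
The sum of these terms is at most $CA\rho\int_Md(x,y)^{1-n}\,dy\leq CA\rho$.
This proves \eqref{eq:far}.

The continuous function $\tilde u=1+Gf-\sum_jGe_j$ satisfies $L\tilde u=Lu$
outside $E^*$, and \eqref{eq:far} shows that $|\tilde u|\leq CA\rho$ on $E^*$.
By the maximum principle, $|u-\tilde u|\leq CA\rho$ on $M$. Hence, for $x$ and
$i$ as above and for small $\rho$,
\[
  |u(x)-1+Ge_i(x)|\leq CA\rho\leq a_0 .
\]
If $d(x,p_i)\geq\sigma$, then $Ge_i(x)\leq C\n{e_i}\sigma^{2-n}\leq Ca_0$. We
conclude that
\begin{equation}\label{eq:uone}
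  u\leq2\ \text{ on }M,\qquad
  |u-1|\leq Ca_0\ \text{ outside }\bigcup_iB(p_i,\sigma).
\end{equation}

\step{3}{The conformal factor near the Cantor sets.}
Let $\mu^i$ be the restriction of $\mu$ to $E^i$, and put $h^i=u+G\mu^i$. On
$B(p_i,2\sigma)$ this function is smooth and $L(h^i-1)=f$. Let $H$ be the
maximum of $|h^i-1|$ on that ball. Since $G\mu^i=h^i$ on $E^i$, integration
against $\nu^i$ and \eqref{eq:nui} give
$\n{\mu^i}\leq Ca_0\sigma^{n-2}(1+H)$. Together with \eqref{eq:uone}, this
yields $|h^i-1|\leq Ca_0(1+H)$ on $\partial B(p_i,2\sigma)$. By the maximum
principle,
\[
  H\leq Ca_0(1+H)+CA\sigma^2 .
\]
For small $a_0$ and $\rho$ we get $H\leq Ca_0$. The interior gradient estimate
then gives $\sigma|\nabla h^i|\leq C(H+A\sigma^2)\leq Ca_0$ on $B(p_i,\sigma)$.

We identify $B(p_i,\sigma)$ with $B$ by normal coordinates divided by $\sigma$.
The kernel $\sigma^{n-2}G$, the measure $\sigma^{2-n}\mu^i$ and the function
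$h^i$ then satisfy \ref{H1} and \ref{H2}, with a constant $K$ that depends only
on $(M,g_0)$. The metric $\gamma=\sigma^{-2}g_0$ satisfies \ref{H3} for small
$\rho$.

\step{4}{Conclusion.}
Apply Theorem \ref{thm:local} in each ball $B(p_i,\sigma)$, and extend the
resulting maps by the identity to a homeomorphism $F$ of $M$. The metric
$g=F_*(u^{4/(n-2)}g_0)$ belongs to $C^\omega\cap W^{1,2}$. By \eqref{eq:uone}
and Theorem \ref{thm:local} (i), it satisfies
$|g-g_0|_{g_0}\leq Ca_0\leq\varepsilon$ for small $a_0$. By \eqref{eq:conf} and
\eqref{eq:ueq}, on $M\setminus E^*$ we have
\[
  R_g\circ F=u^{-\frac{n+2}{n-2}}\big(c_n(f+1-u)+R_{g_0}u\big).
\]
Since $0<u\leq2$ and $f\geq cA$, the right-hand side is at least $|\kappa|$
when $A$ is large in terms of $\kappa$ and $g_0$. Lemma \ref{lemm:remov} shows
that $R_g\geq\kappa$ in distributions on $M$. This completes the proof of
Theorem \ref{thm:main}. \qed

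\section{Proof of Theorem \ref{thm:Dini} and Corollary \ref{cor:iff}}\label{sec:Dini}

We shall use two consequences of the concavity of $\omega$:
\begin{equation}\label{eq:concave}
  \omega(s)\leq(1+s/r)\,\omega(r)\quad(s,r>0),\qquad
  \omega(r)\geq\omega(1)r\quad(0<r\leq1).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:Dini}]
We mollify $g$ and then run the Ricci--DeTurck flow.

\step{1}{Mollification.}
Fix a finite atlas and a subordinate partition of unity $\{\theta_i\}$. Let
$g_{i,\tau}$ be the convolution of $g$, in the $i$th chart, with a non-negative
mollifier at scale $\tau$, and put $g_\tau=\sum_i\theta_ig_{i,\tau}$. The
metrics $g_\tau$ are bounded in $C^\omega$, and they converge to $g$ uniformly
and in $W^{1,2}$. Near $\supp\theta_i$,
\begin{equation}\label{eq:moll}
  \n{g_{i,\tau}-g}_{L^2}=O(\tau),\qquad
  \n{\partial^2g_{i,\tau}}_{L^2}=o(\tau^{-1}).
\end{equation}
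We claim that
\begin{equation}\label{eq:L1}
  \int_M(\kappa-R_{g_\tau})_+\,d\vol_{g_\tau}\to0\qquad(\tau\to0).
\end{equation}

We first work in the $i$th chart and denote convolution by a superscript
$\tau$, so that $g^\tau=g_{i,\tau}$. Write $V=\mathcal A(g)\partial g$, and let
$\mathcal R(g)$ be the right-hand side of \eqref{eq:R}. Then
\begin{align*}
  \mathcal R(g^\tau)-\mathcal R(g)^\tau
  ={}&\partial\big[(\mathcal A(g^\tau)-\mathcal A(g))\partial g^\tau\big]
  +\partial\big[\mathcal A(g)(\partial g)^\tau-(\mathcal A(g)\partial g)^\tau\big]\\
  &+\big[Q(g^\tau,\partial g^\tau)-Q(g,\partial g)^\tau\big].
\end{align*}
Each of the three terms tends to zero in $L^1_\loc$. For the first one, use
\eqref{eq:moll} and $\mathcal A(g^\tau)\to\mathcal A(g)$ in $W^{1,2}_\loc$. For
the second one, use the commutator lemma \cite[Lemma II.1]{DL89}: if
$b\in W^{1,2}_\loc$ and $v\in L^2_\loc$, then
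$\partial(bv^\tau-(bv)^\tau)\to0$ in $L^1_\loc$. For the third one, both parts
converge to $Q(g,\partial g)$. By assumption,
$\mathcal R(g)^\tau\geq\kappa(\sqrt{\det g})^\tau$. It follows that
$(\kappa-R_{g_{i,\tau}})_+\to0$ in $L^1(\supp\theta_i)$.

In any chart, the scalar curvature of a smooth metric $\gamma$ has the form
$\mathcal B(\gamma)\partial^2\gamma+Q'(\gamma,\partial\gamma)$, with $Q'$
quadratic in $\partial\gamma$. Hence
\begin{align*}
  R_{g_\tau}-\sum_i\theta_iR_{g_{i,\tau}}
  ={}&\sum_i\theta_i\big(\mathcal B(g_\tau)-\mathcal B(g_{i,\tau})\big)\partial^2g_{i,\tau}\\
  &+\mathcal B(g_\tau)\sum_i\big(\partial^2(\theta_ig_{i,\tau})-\theta_i\partial^2g_{i,\tau}\big)\\
  &+\Big[Q'(g_\tau,\partial g_\tau)-\sum_i\theta_iQ'(g_{i,\tau},\partial g_{i,\tau})\Big].
\end{align*}
The first line tends to zero in $L^1$ by \eqref{eq:moll}. So do the other two,
because $g_{i,\tau}\to g$ in $C^0\cap W^{1,2}$ and $\sum_i\theta_i=1$. This
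proves \eqref{eq:L1}.

\step{2}{An integrable curvature bound.}
Let $\eta\leq\eta_n$ be a small dimensional constant. Fix a smooth metric
$\bar g$ so close to $g$ that Lemma \ref{lemm:Simon} applies to $g_\tau$ for
all small $\tau$. Let $g_\tau(t)$, $0\leq t\leq T\leq1$, be the resulting
flows. From now on, norms and distances refer to $\bar g$, and constants do not
depend on $\tau$. We claim that
\begin{equation}\label{eq:curv}
  |g_\tau(t)-g_\tau(0)|+t\,|R_{g_\tau(t)}|\leq C\omega(\sqrt t)\qquad(0<t\leq T).
\end{equation}

Fix $x_0\in M$. Extend $g_\tau(0,x_0)-\bar g(x_0)$ by radial parallel
transport, cut it off at a fixed small radius, and add $\bar g$. This gives a
smooth tensor $W$ with $W(x_0)=g_\tau(0,x_0)$ and $|W-\bar g|\leq C(n)\eta$,
whose derivatives are bounded uniformly in $x_0$ and $\tau$. Put
$w=g_\tau(t)-W$ and $\mathcal L=g_\tau(t)^{ab}\nabla_a\nabla_b$. Then
$|w|\leq C(n)\eta$ and $|w(0,x)|\leq C\omega(d(x,x_0))$. By \eqref{eq:RDT},
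\[
  (\partial_t-\mathcal L)|w|^2\leq-|\nabla w|^2+C(n)|w||\nabla w|^2+C\leq C
\]
if $\eta$ is small. Choose a smooth function $\phi\sim d(\cdot,x_0)^2$ with
$|\nabla^2\phi|\leq C$. For $0<r\leq\sqrt T$ and a large constant $C'$, consider
\[
  \Psi=C'\omega(r)^2\Big(1+\frac{\phi+C't}{r^2}\Big).
\]
By \eqref{eq:concave}, we have $\Psi\geq|w|^2$ at $t=0$ and
$(\partial_t-\mathcal L)(\Psi-|w|^2)\geq0$. The maximum principle gives
\[
  |w|\leq C\omega(r)\quad\text{on }[0,r^2]\times B(x_0,r).
\]
Taking $r=\sqrt t$, we obtain the first bound in \eqref{eq:curv}.

On $[r^2/2,r^2]\times B(x_0,r)$, we write one factor $\nabla g$ in
\eqref{eq:RDT} as $\nabla w+\nabla W$ and view the equation as a linear system
for $w$. Its principal part is scalar. After parabolic rescaling to unit size,
Lemma \ref{lemm:Simon} shows that the coefficients are bounded in $C^1$ and
that the source term is $O(r)$ in $C^1$. The interior Schauder estimates give
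\[
  r|\nabla w|+r^2|\nabla^2w|\leq C(\omega(r)+r)\leq C\omega(r)
  \quad\text{at }(r^2,x_0).
\]
Since $|R_{g_\tau(t)}|\leq C(1+|\nabla w|^2+|\nabla^2w|)$, the second bound in
\eqref{eq:curv} follows.

\step{3}{Passage to the limit.}
The quantity
\[
  Y_\tau(t)=\int_M(\kappa-R_{g_\tau(t)})_+\,d\vol_{g_\tau(t)}
\]
is invariant under diffeomorphisms, so we may compute it along the Ricci flow.
There we have $(\partial_t-\Delta)R=2|\mathrm{Ric}|^2\geq0$ and
$\partial_t\,d\vol=-R\,d\vol$. Kato's inequality gives
$Y_\tau'\leq\n{R}_{L^\infty}Y_\tau$. By \eqref{eq:curv}, (D) and \eqref{eq:L1},
\[
  Y_\tau(t)\leq Y_\tau(0)\exp\Big(C\int_0^1\frac{\omega(r)}{r}\,dr\Big)\to0
  \qquad(\tau\to0).
\]
For fixed $t>0$, Lemma \ref{lemm:Simon} shows that a subsequence of $g_\tau(t)$
converges smoothly to a metric $\tilde g_t$. Then $R_{\tilde g_t}\geq\kappa$,
and $|\tilde g_t-g|\leq C\omega(\sqrt t)$ by \eqref{eq:curv}. Letting $t\to0$
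finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:iff}]
If (a) holds, Theorem \ref{thm:Dini} gives (b). It also gives (c), since no
smooth metric on $\T^n$ has positive scalar curvature \cite{SY79b,GL80}.

Suppose that (a) fails. Then (c) fails by Theorem \ref{thm:main} (ii). Fix a
smooth metric $g_0$ on $M$ and $\kappa>\min R_{g_0}$. If (b) were true, Theorem
\ref{thm:main} (ii) would make $g_0$ a uniform limit of smooth metrics with
scalar curvature at least $\kappa$. Gromov's theorem \cite{Gro14,Bam16} would
then give $R_{g_0}\geq\kappa$, which is a contradiction.
\end{proof}

\end{document}
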